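\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=22mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\xb}{\bar x}
\newcommand{\eb}{\bar\varepsilon}
\newcommand{\tin}{t_{\mathrm{in}}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\hd}{\hat\delta}
\newcommand{\hm}{\hat m}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}

\title{\bfseries The Large-Population Limit of Finite-State Games\\ through Shock Formation and Development}
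\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Markov Nash equilibria of $N$-player games on a finite state space, on horizons for which the master equation of the mean field game is no longer smooth. On such horizons the Nash system was known to converge only for particular two-state games, where a symmetry fixes the discontinuity. We prove convergence for any number of states, through a nondegenerate first singularity and on a further time interval independent of $N$. No monotonicity, potential structure or symmetry between the states is assumed. The limit solves the master equation off a shock surface, which moves at the speed of a travelling wave of the Nash system. In this regime, this answers the question of Gomes, Velho and Wolfram of which solution encodes the mean field limit. The error is $O(1/N)$ away from the shock and exactly of order $N^{-1/4}$ at the first singular time. The proof turns the three-zone construction of Wang, Yang and Zhang for the viscous Burgers equation into barriers for a nonconservative lattice system.
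\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the limit $N\to\infty$ of a game in which $N$ identical players move on the states $\{1,\dots,q\}$. A player in state $i$ chooses jump rates $\alpha_j\ge0$, $j\ne i$. She pays $L_i(x,\alpha)$ per unit time and $y_i^{\rm in}(x)$ at the end, where $x$ is the distribution of the other players. Set
\[
H_i(x,z)=\sup_\alpha\Big\{\sum_{j\neq i}\alpha_jz_j-L_i(x,\alpha)\Big\}.
\]
We let $t$ run backwards: the game ends at $t=\tin<0$, and $t-\tin$ is the time left to play.

Let $\Sigma\subset\R^q$ be the probability simplex, $h=1/N$, $e_{ij}=e_j-e_i$ and $\Delta_eu(x)=u(x+he)-u(x)$. Let $y_i^N(t,x)$ be the equilibrium cost of a player in state $i$ when the whole population has distribution $x\in\Sigma\cap h\mathbb Z^q$, $x_i>0$. The Markov Nash equilibrium is given by the \emph{Nash system} \cite{GMS}
\begin{equation}\label{nash}
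\left\{\begin{aligned}
&\pa_ty^N_i=-H_i(x^{(i)},z^i)+\sum_{k\ne j}\big(Nx_k-1_{k=i}\big)\,\pa_{z_j}H_k(x^{(k)},z^k)\,\Delta_{e_{kj}}y^N_i,\\
&y_i^N(\tin,x)=y_i^{\rm in}(x^{(i)}),
\end{aligned}\right.
\end{equation}
where $z^k_j=y^N_k(x)-y^N_j(x+he_{kj})$ and $x^{(i)}=(x-he_i)/(1-h)$. For a jump $e=e_{ij}$ and a family $r=(r_{e'})$ of vectors in $\R^q$, write
\[
p_e(x,y,r)=x_i\,\pa_{z_j}H_i\big(x,(y_i-y_k-(r_{e_{ik}})_k)_{k\ne i}\big)\ge0 .
\]
The formal limit of \eqref{nash} is the \emph{master equation}
\begin{equation}\label{master}
\pa_ty=\beta(x,y)\cdot\nabla y+f(x,y),\qquad y(\tin,\cdot)=y^{\rm in},
\end{equation}
with $\beta=\sum_ep_e(x,y,0)\,e$ and $f_i=-H_i(x,(y_i-y_k)_{k\ne i})$. Its characteristics
\begin{equation}\label{char}
\dot{\mathsf x}=-\beta(\mathsf x,\mathsf y),\qquad\dot{\mathsf y}=f(\mathsf x,\mathsf y),\qquad(\mathsf x,\mathsf y)(\tin,a)=(a,y^{\rm in}(a)),
\end{equation}
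are the equilibria of the mean field game. When they cross, the equilibrium ceases to be unique and \eqref{master} forms a shock. We determine what the $N$-player game does at that moment and for a fixed time afterwards.

\subsection{Background}

Mean field games were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC}. Identifying the limit of the Nash system is known as the convergence problem. Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} solved it when the master equation has a smooth solution, as it does under the Lasry--Lions monotonicity condition. On finite state spaces, Gomes, Mohr and Souza \cite{GMS} treated short horizons. Bayraktar and Cohen \cite{BC} and Cecchin and Pelino \cite{CP} treated smooth solutions on any horizon. For diffusions without uniqueness, Lacker \cite{La} proved that limit points are weak mean field equilibria. This does not say which equilibrium occurs, or whether there is a limit.

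Gomes, Velho and Wolfram \cite{GVW} computed shocks in \eqref{nash} numerically. They pointed out that, for \eqref{master}, ``the appropriate notion of solutions [\dots], which encodes the mean field limit, is not clear''. One reason is that \eqref{master} is not in conservation form, so it does not determine the speed of a discontinuity.

The convergence theorems for \eqref{nash} past a shock that we know from the literature are those of Cecchin, Dai Pra, Fischer and Pelino \cite{CDFP} and of Bayraktar and Zhang \cite{BZ}. Both treat a specific two-state game that is invariant under exchange of the states. The shock then rests at the symmetric distribution. A sign property of the equilibrium keeps the population from crossing it, so the shock layer need not be resolved. Other selection results concern different limits or models, such as vanishing common noise in potential games \cite{CD} and linear-quadratic diffusive games \cite{DF,CDi}.

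Our method comes from the study of inviscid limits. Il'in \cite{Il} described the viscous structure of a forming scalar shock by matched asymptotics, and Goodman and Xin \cite{GX} treated developed shocks of systems. Chaturvedi and Graham \cite{CG}, and Anderson, Chaturvedi and Graham \cite{ACG}, obtained sharp rates up to the formation time. Wang, Yang and Zhang \cite{WYZ} carried the Burgers analysis a fixed time further. They join an outer expansion, an inner profile at the formation point, and a shock profile whose strength grows from zero. A parity cancellation keeps the phase of the profile bounded over the whole, unbounded, range of rescaled times. We take both the three zones and this cancellation from \cite{WYZ}. The stability argument there rests on conservation of mass. It is not available for \eqref{nash}, and we replace it.

\subsection{Main results}

We normalize the first singular time to be $t=0$.

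\begin{ass}\label{ass}
The functions $y_i^{\rm in}$ are smooth, $H_i$ and $\pa_zH_i$ are locally Lipschitz, and the following hold.
\begin{enumerate}
\item[(H1)] Equation \eqref{master} has a continuous solution $y^0$ on $[\tin,0]\times\Sigma$. It is $C^\infty$ except at one point $(0,x_*)$, with $x_*$ interior to $\Sigma$. Each $H_i$ is $C^\infty$ near the values that its arguments take along $y^0$.
\item[(H2)] Let $y_*=y^0(0,x_*)$, and let $a_*$ label the characteristic through $(0,x_*,y_*)$. At $(0,a_*)$ the Jacobian $J=\det\pa_a\mathsf x$ satisfies $J=0$, $\pa_tJ<0$, $\nabla_aJ=0$ and $\nabla_a^2J>0$.
\item[(H3)] If $n_*\neq0$ annihilates the range of $\pa_a\mathsf x(0,a_*)$, then $n_*\cdot\beta(x_*,y_*)\ne0$.
\item[(H4)] Near the argument given by $(x_*,y_*)$, each rate $\pa_{z_j}H_i$ is either positive or identically zero.
\end{enumerate}
\end{ass}

Condition (H2) is the usual nondegeneracy condition for a first singularity, and (H3) says that the new shock is moving. Condition (H4) allows entropic costs, and also quadratic costs when the components of $y_*$ are distinct.

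We summarize the notation of Section~3. Near $(0,x_*)$ there are smooth space-time coordinates $(\tau,\xb,x')$ in which the characteristics fold along a cusp with edge $\{\tau=\xb=0\}$. The variable $x'\in\R^{q-2}$ runs along the edge. The function
\[
d=(\tau^6+\xb^4)^{1/12}
\]
measures the distance to the edge, and it is extended so that $d\asymp1$ away from $(0,x_*)$. For $\tau>0$ and $|\xb|\ll\tau^{3/2}$ there are three nearby mean field equilibria. We denote the values of the two outer ones by $y^\pm$.

The jump condition comes from the travelling waves $Y((n\cdot x+\mathfrak c\,t)/h)$ of the principal part of \eqref{nash}, with $x$ frozen in the rates:
\begin{equation}\label{tw}
\mathfrak c\,Y'=\sum_ep_e\big(x,Y,(Y(\cdot+n\cdot e')-Y)_{e'}\big)\big(Y(\cdot+n\cdot e)-Y\big),\qquad Y(\pm\infty)=y^\pm .
\end{equation}
Proposition~\ref{profile} constructs these waves and their speed $\mathfrak c(x,y^-,y^+,n)$.

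\begin{theorem}\label{thm}
Under Assumption~\ref{ass} there are $\eb,c,C,N_0>0$ and an extension of $y^0$ to $[\tin,\eb]\times\Sigma$ with the following properties.
\begin{enumerate}
\item[(i)] The function $y^0$ solves \eqref{master} classically off the closure of a hypersurface $\Gamma=\{\tau>0,\ \rho=0\}$, where $\rho=\xb-s(\tau,x')$ and $s=O(\tau^2)$. Its traces on $\Gamma$ are $y^\pm$. They satisfy $|y^+-y^-|\asymp\sqrt\tau$ and
\begin{equation}\label{jump}
\pa_t\rho=\mathfrak c(x,y^-,y^+,\nabla\rho).
\end{equation}
\item[(ii)] For $N\ge N_0$, $t\in[\tin,\eb]$ and every lattice point with $x_i>0$,
\begin{equation}\label{main}
|y_i^N-y_i^0|\le\frac{C}{N\,(d+N^{-1/4})^{3}}+C\sqrt\tau\,e^{-cN\sqrt\tau\,|\rho|}.
\end{equation}
The last term is present only near $(0,x_*)$, where $\tau>0$.
\item[(iii)] Let $\cU$ be the Burgers profile \eqref{pearcey}, and let $y_c,\kappa_c$ be the smooth vectors in \eqref{coords}. For every $L$, uniformly on $|t|\le LN^{-1/2}$, $d\le LN^{-1/4}$,
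\[
y^N=y_c+N^{-1/4}\,\cU(N^{1/2}\tau,N^{3/4}\xb)\,\kappa_c+o(N^{-1/4}).
\]
In particular, the maximal error at $t=0$ is exactly of order $N^{-1/4}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $t_0\le\eb$ and $(t_0,x_0)\notin\overline\Gamma$. Let $\mathsf x(t)$ be the mean field equilibrium through $(t_0,x_0,y^0(t_0,x_0))$. The empirical distribution $x^N(t)$ of the $N$-player equilibrium started from $x_0^N$ at $t_0$ satisfies
\[
\mathbb E\sup_{\tin\le t\le t_0}|x^N(t)-\mathsf x(t)|\le C(t_0,x_0)\big(N^{-1/2}+|x_0^N-x_0|\big).
\]
\end{corollary}

\begin{remark}
For two states, $y_1-y_2$ solves a scalar balance law. Even then \eqref{jump} is in general not its Rankine--Hugoniot condition; see Remark~\ref{two}. So Theorem~\ref{thm} is not a statement about entropy solutions. That the shocks of a nonconservative scheme depend on the scheme is known from the work of Hou and LeFloch \cite{HL}.
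\end{remark}

\begin{remark}
Assumption~\ref{ass} can be met for every $q$. Take $H_i=\sum_je^{z_j}$, and choose $x_0,y_0,\kappa_0$ with $\beta\ne0$ and $w=\pa_y\beta\,\kappa_0\ne0$ at $(x_0,y_0)$. Put $y^{\rm in}=y_0+\varepsilon g((x-x_0)/\varepsilon^2)\kappa_0$ with $g\in C_c^\infty$. In the rescaled variables, $J=1-\varepsilon^{-1}(t-\tin)\,w\cdot\nabla g+O(\varepsilon)$ in $C^2$. It suffices that $\varepsilon$ be small and that $w\cdot\nabla g$ have a unique, nondegenerate maximum, at which $\beta\cdot\nabla g\ne0$.
\end{remark}

\begin{remark}
The theorem is local in time after the singularity, because the proof uses the weakness of the shock. It does not cover strong or interacting shocks. Condition (H3) also excludes standing shocks, such as those of \cite{CDFP,BZ}.
\end{remark}

\section{Proof Overview}

All components of $y^N$ are driven, up to lower-order terms, by the same Markov generator. The generator depends on the whole vector, so the system has no comparison principle. However, a travelling wave can be found on the straight segment joining its end states. We therefore write
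\[
y^N=Z(t,x,\theta)+\Psi .
\]
Here $\theta$ is one linear component of $y^N$, and $Z(t,x,\cdot)$ is a line which, on the shock, is the chord from $y^-$ to $y^+$. The scalar $\theta$ solves a monotone lattice equation whose rates are perturbed by $O(\Psi)$. The vector $\Psi$ solves a linear equation with a maximum principle. We bound $\Psi$ by $h/d^2$, one power of $d$ better than the error in $\theta$. This gain closes the argument. No gradient estimate is needed, because a lattice difference is bounded by a supremum norm.

The barriers for $\theta$ follow the three zones of \cite{WYZ}, with $h$ in the role of the viscosity. The outer zone is $d\gg h^{1/4}$, the inner zone is $d\lesssim h^{1/4}$, and the shock zone is $\tau\gg h^{1/2}$, $|\rho|\ll\tau^{3/2}$. In the shock zone we interpolate between the two outer branches with the exact lattice wave. Its phase is the integral of the local jump, as in the Cole--Hopf formula. With this choice the terms of critical size cancel, and no higher-order profiles are required. The remaining errors are absorbed by a bounded phase shift and a decaying tail, a device that goes back to Fife and McLeod \cite{FM}.

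\section{Mean Field Structure}

In this section we construct $y^0$ and reduce the problem to a scalar operator. Section~3.1 describes the cusp, Section~3.2 constructs the shock, and Section~3.3 introduces the line $Z$. The geometry is that of multidimensional scalar shocks; compare \cite{YZ}.

\subsection{Cusp coordinates}

Since $\pa_tJ\ne0$, the kernel of $\pa_a\mathsf x(0,a_*)$ is spanned by one vector. Its image $\kappa_*$ under $\pa_a\mathsf y$ is nonzero, because $a\mapsto(\mathsf x,\mathsf y)$ is an immersion. Fix a linear form $\ell$ with $\ell\kappa_*=1$, and write $\theta=\ell y$. Choose affine coordinates $(x^1,x')$ on $\Sigma$, centered at $x_*$, with $\nabla x^1=n_*$.

The manifold $\mathcal M$ swept out by \eqref{char} is then locally a graph $x^1=\mathcal X(t,x',\theta)$, $y=\mathcal Y(t,x',\theta)$. The Jacobian $J$ is a nonvanishing multiple of $\mathcal X_\theta$, and we choose the sign of $n_*$ so that the factor is positive. By (H2), the equation $\mathcal X_{\theta\theta}=0$ defines a smooth function $\theta_c(t,x')$. Set $\vt=\theta-\theta_c$ and
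\begin{equation}\label{coords}
\xb=x^1-\mathcal X,\qquad\tau=-\mathcal X_\theta,\qquad y_c=\mathcal Y,\qquad\kappa_c=\mathcal Y_\theta\qquad\text{at }\theta=\theta_c .
\end{equation}
At $(0,x_*)$ we have $\pa_t\tau>0$ and $\nabla\tau=0$. Moreover $\tau(0,x')\le-c|x'|^2$. On $\mathcal M$,
\begin{equation}\label{cubic}
\xb=-\tau\vt+\eta(x')\vt^3+O(|\tau||\vt|^3+\vt^4),\qquad\eta>0 .
\end{equation}

Let $\pa_\tau,\pa,\pa'$ be the derivatives in the coordinates $(\tau,\xb,x')$, so that $\pa=\pa_{x^1}$. The symbol $\nabla$ always means the spatial gradient at fixed $t$. Write
\[
\cT_y=\pa_t-\beta(x,y)\cdot\nabla=A\,\pa_\tau-B\,\pa-\beta^\flat\cdot\pa' ,
\]
where $A,B,\beta^\flat$ are smooth in $(t,x,y)$. On the edge, with $y=y_c$, define the functions of $x'$
\[
\gamma=A,\qquad D=\tfrac12\sum_ep_e(x,y_c,0)(e\cdot\nabla\xb)^2,\qquad\nu=D/\gamma .
\]
They are positive by (H2) and (H3). Differentiating \eqref{cubic} along \eqref{char} gives, on $\mathcal M$,
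\begin{equation}\label{AB}
A=\gamma+O(|\tau|+|\vt|),\qquad B=\gamma\vt+O(|\tau|+\vt^2).
\end{equation}
In particular $\nabla\xb\cdot\pa_y\beta\,\kappa_c=\gamma$ on the edge.

We write $u=O_*(d^r)$ if $|\pa_\tau^j\pa^k\pa'^{\,l}u|\lesssim d^{r-2j-3k}$ up to a fixed large order. In that case
\begin{equation}\label{rule}
\nabla u=\pa u\,\nabla\xb+O_*(d^{r-2}),\qquad\cT_yu=O(d^{r-2})\quad\text{if }|y-y_c|\lesssim d .
\end{equation}

For $\tau\le0$, equation \eqref{cubic} has one small root. For $\tau>0$ and $\pm\xb\ge-c_0\tau^{3/2}$, with $c_0$ small, we take the largest or the smallest root, respectively. These define the branches $\theta^\pm,y^\pm$. Let $V$ be the corresponding root of $\xb=-\tau V+\eta V^3$.

\begin{lemma}\label{branch}
On each branch, $\vt=V+O_*(d^2)$ and $P:=\pa\theta\asymp d^{-2}$. With $\theta_1=\nu\,\pa P/P$, and with $\cT$ the transport operator of the branch,
\begin{equation}\label{TP}
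\cT P=\gamma P^2+O_*(d^{-3}),\qquad(\cT-\gamma P)\theta_1=D\,\pa P+O(d^{-4}).
\end{equation}
\end{lemma}

\begin{proof}
Divide $(\tau,\xb,\vt)$ by $(d^2,d^3,d)$. Then \eqref{cubic} becomes a smooth $O(d)$ perturbation of the cubic, on a compact set where the chosen root is simple. The implicit function theorem gives the expansion, and $\pa V=(3\eta V^2-\tau)^{-1}\asymp d^{-2}$.

Next, $\pa\cT u=\cT\pa u-\pa[\beta]\cdot\nabla u$ and $\pa y=(\kappa_c+O_*(d))P$. Applying $\pa$ to $\cT\theta=\ell f$ and using \eqref{rule} gives the first identity. Hence $\cT\log P=\gamma P+O_*(d^{-1})$. Applying $\pa$ once more gives $(\cT-\gamma P)(\pa P/P)=\gamma\,\pa P+O(d^{-4})$. Since $\cT\nu=O(1)$, the second identity follows.
\end{proof}

\subsection{Shock development}

We look for solutions of \eqref{tw} of the form
\[
Y(r)=\bar y+\delta\ph(\delta r)\kappa,\qquad y^\pm=\bar y\pm\tfrac12\delta\kappa,\qquad\mathfrak c=n\cdot\beta(x,\bar y)+\delta k,
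\]
with $\ell\kappa=1$ and $\ph(\pm\infty)=\pm\frac12$. Put $\mu=(x,\bar y,\kappa,\delta,n)$, $n_e=n\cdot e$ and $\mathsf d_e\ph=(\ph(\cdot+\delta n_e)-\ph)/\delta$. Then \eqref{tw} is the equation $\cE=0$, where
\begin{equation}\label{E}
\cE(\ph,k;\mu)=\delta^{-1}\Big[\sum_ep_e\big(x,\bar y+\delta\ph\kappa,\delta^2\kappa\,\mathsf d\ph\big)\mathsf d_e\ph-\big(n\cdot\beta(x,\bar y)+\delta k\big)\ph'\Big].
\end{equation}
At $\delta=0$ this becomes $D_\mu\ph''+\gamma_\mu\ph\ph'-k\ph'$, with $D_\mu=\frac12\sum p_e(x,\bar y,0)n_e^2$ and $\gamma_\mu=n\cdot\pa_y\beta\,\kappa$. Set
\[
\mu_*=(x_*,y_*,\kappa_*,0,n_*),\qquad b=\frac1{8\nu(0)},\qquad\ph_*(\xi)=\tfrac12\tanh(2b\xi).
\]

\begin{prop}\label{profile}
Fix $j$. For $\mu$ near $\mu_*$ there are $C^j$ functions $k(\mu)$ and $\ph(\xi;\mu)$ with $\cE=0$. The function $\ph-\ph_*$ and its derivatives in $(\xi,\mu)$ up to order $j$ are $O(e^{-2b|\xi|})$. At $\delta=0$ we have $k=0$ and $\ph=\frac12\tanh(\gamma_\mu\xi/4D_\mu)$. Finally,
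\begin{equation}\label{Elip}
\big|\cE(\ph(\cdot;\mu),k(\mu);\hat\mu)\big|\lesssim|\mu-\hat\mu|\,e^{-2b|\xi|}.
\end{equation}
\end{prop}

The proof is in Appendix~A. From now on, ``smooth'' means $C^j$ for a fixed large $j$.

\begin{remark}\label{two}
Let $q=2$, $n\cdot e_{12}=1$, $\theta=y_1-y_2$ and $w=(y_1+y_2)/2$. Regard $n\cdot\beta$ as a function $\beta(\theta)$, and let $\Delta$ be the forward unit difference. Integrating \eqref{tw} and shifting the backward term gives $\mathfrak c\,\delta=\int\beta(\theta+\frac12\Delta\theta-\Delta w)\,\Delta\theta\,dr$. Since $\int\ph_*'^2=\gamma/12D$, as $\mu\to\mu_*$ we obtain
\[
\mathfrak c=\frac1\delta\int_{\theta^-}^{\theta^+}\beta\,d\theta-\frac{\gamma^2}{12D}(w^+-w^-)\,\delta+o(\delta^2).
\]
The first term is the Rankine--Hugoniot value.
\end{remark}

Write $\lambda=\sqrt\tau$ for $\tau>0$.

\begin{prop}\label{front}
Near $\lambda=0$, $x'=0$, equation \eqref{jump} has a solution $s=\lambda^4w(\lambda,x')$ with $w$ smooth. On $\Gamma$, the parameters $\mu$ are smooth in $(\lambda,x')$. With $m=\frac12(\theta^++\theta^-)$ and $\kappa_s=(y^+-y^-)/\delta$, we have there
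\begin{equation}\label{parity}
\begin{gathered}
\delta\asymp\lambda,\qquad m-\theta_c=O_*(\lambda^2),\qquad\kappa_s-\kappa_c=O_*(\lambda^2),\\
P^+-P^-=O(\lambda^{-1}),\qquad\theta_1^++\theta_1^-=O(\lambda^{-2}).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Equation \eqref{jump} says that $\cT_{\bar y}\rho=\delta k$, that is,
\begin{equation}\label{fronteq}
A\,\pa_\tau s+B-\beta^\flat\cdot\pa's+\delta k=0 .
\end{equation}
The quotients $\vt^\pm/\lambda$ are smooth in $(\lambda,\xb/\lambda^3,x')$. At $\xb=0$ we have $V^\pm=\pm\lambda/\sqrt\eta$ and $\pa V^\pm=1/2\tau$. So at $\xb=\lambda^4w$, by \eqref{AB},
\[
B(t,x,\bar y)=\lambda^2\big(\tfrac12\gamma w+B_1(x')+O(\lambda)\big)
\]
for some smooth $B_1$, with a smooth remainder. Since $k$ vanishes at $\delta=0$, the term $\delta k$ is $\lambda^2$ times a smooth function. Also $\pa_\tau s=\lambda^2(2w+\frac12\lambda w_\lambda)$.

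Divide \eqref{fronteq} by $\lambda^2$ and solve for $\lambda^{-2}\pa_\tau s$. After subtracting a smooth function of $x'$ from $w$, we obtain
\[
w_\lambda+5w/\lambda=F(\lambda,x',w,\pa'w),\qquad F\text{ smooth}.
\]
With $\pi$ standing for $\pa'w$, the characteristic equations are
\[
\dot x'=-F_\pi,\qquad\dot w+5w/\lambda=F-\pi\cdot F_\pi,\qquad\dot\pi+5\pi/\lambda=F_{x'}+F_w\pi .
\]
We impose $(x',w,\pi)=(a',0,0)$ at $\lambda=0$. The bounded solution of $\dot u+5u/\lambda=g$ is $\lambda\int_0^1r^5g(r\lambda)\,dr$. So the system is a contraction for small $\lambda$. Rescaling the interval to $[0,1]$ shows that its solution is smooth in $(\lambda,a')$.

The map $a'\mapsto x'$ is a local diffeomorphism. The bounded quantity $u=\pa_{a'}w-\pi\cdot\pa_{a'}x'$ solves $\dot u+5u/\lambda=F_wu$, and so it vanishes. Hence $\pi=\pa'w$, and $w$ solves the equation. Finally, \eqref{parity} follows from Lemma~\ref{branch}, the bound $s=O(\lambda^4)$, and the symmetry $V^+(\tau,\xb)=-V^-(\tau,-\xb)$.
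\end{proof}

Near $(0,x_*)$ we set $y^0=y^\pm$ where $\tau>0$ and $\pm\rho>0$. Elsewhere we continue $y^0$ by characteristics, after extending $y^0(0,\cdot)$ smoothly across $\pa\Sigma$. This proves Theorem~\ref{thm}(i). We write $\theta^0=\ell y^0$.

\subsection{Reduction to a scalar operator}

The set $\{t\le\eb,\ \tau\ge0,\ |\xb|\le2\tau^{3/2}\}$ shrinks to $(0,x_*)$ as $\eb\to0$. We keep the local objects in a fixed small neighborhood of that point and extend them smoothly outside it, with $d,P,\gamma$ positive and $\ell\kappa_c=1$. Outside, $d\asymp1$, so \eqref{TP} remains true. Since $\tau=\gamma(0)t+O(t^2+|x|^2)$, we can extend $\tau$ by cutting off the remainder, in such a way that
\begin{equation}\label{Ttau}
\cT_y\tau\ge c>0\quad\text{everywhere, for $y$ near the range of }y^0 .
\end{equation}

Fix a cutoff $\chi$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Fix a smooth step $\varkappa$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and satisfies $\varkappa'\ge\varkappa(1-\varkappa)\ge0$. Put
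\[
d_h=d+h^{1/4},\qquad T=h^{-1/2}\tau,\qquad\zeta=\lambda\rho/h,\qquad\cZ=\{\tau>0,\ |\rho|\le2c_1\lambda^3\},
\]
where $c_1<c_0/4$ is a small constant. Both branches exist on $\cZ$, and $d\asymp\lambda$ there. We call $\cZ\cap\{|\zeta|\le2\}$ \emph{the strip}.

For a function $F$ with branches $F^\pm$, let $\widetilde F=\varkappa(\zeta)F^++(1-\varkappa(\zeta))F^-$ on $\cZ$, and $\widetilde F=F$ elsewhere. It is smooth on $\{d\ge K_0h^{1/4}\}$ for a fixed large $K_0$. Define
\[
\kappa^0=\kappa_c+1_{\tau>0}\,\chi(\xb/\lambda^3)(\kappa_s-\kappa_c),\qquad Z^0(t,x,\theta)=y^0+\kappa^0(\theta-\theta^0),
\]
and, with $\chi$ evaluated at $d/(K_0h^{1/4})$,
\[
Z=\chi\,(y_c+\kappa_c\vt)+(1-\chi)\widetilde{Z^0}.
\]
Then $Z$ is affine in $\theta$ and $\ell Z=\theta$. We denote its slope by $\kappa$.

\begin{lemma}\label{Z}
Let $|\theta-\theta^0|+|y-y^0|\lesssim d_h$. With derivatives taken at fixed $\theta$,
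\[
|\nabla Z|+|\nabla\kappa|\lesssim d_h^{-1},\qquad|\cT_yZ|+|\cT_y\kappa|\lesssim1,\qquad|\nabla^2Z|\lesssim d_h^{-4}+h^{-1}1_{\rm strip}.
\]
Moreover $Z=y_c+\kappa_c\vt+O(d_h^2)$ and $Z=Z^0+O(hd_h^{-2})$.
\end{lemma}

\begin{proof}
On each branch, $Z^0-y_c-\kappa_c\vt$ is affine in $\vt$ with coefficients $O_*(d^2)$, by \eqref{parity}. The difference of the two branches of $Z^0$ is independent of $\theta$. It is $O_*(\lambda^2)$ and vanishes on $\Gamma$, by the definition of $\kappa_s$. So it is $O(h\lambda^{-2})$ in the strip. There $|\nabla\zeta|\lesssim\lambda/h$, $|\nabla^2\zeta|\lesssim(\lambda/h)^2$ and $|\cT_y\zeta|\lesssim\lambda^2/h$. The bounds now follow from \eqref{rule}.
\end{proof}

For a scalar function $u$ define
\[
\cG(u,r)=\sum_ep_e(x,Z(u),\kappa r)\,r_e,\qquad\cR[u]=\pa_tu-h^{-1}\cG(u,\Delta u)-\ell f(x,Z(u)),
\]
where $Z(u)=Z(t,x,u)$. Write $\beta(u)=\beta(x,Z(u))$, let $\beta_u$ be its derivative in $u$, and set
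\[
\cT_u=\pa_t-\beta(u)\cdot\nabla,\qquad\mathcal D_u=\tfrac12\sum_ep_e(x,Z(u),0)(e\cdot\nabla)^2 .
\]
In error terms, absolute values denote suprema over the segments $[x,x+he]$. Taylor's formula gives
\begin{align}
\cR[u]&=\cT_uu-h\mathcal D_uu-\ell f+O\big(h|\nabla u|^2+h^2|\nabla^3u|\big),\label{T1}\\
\cR[u+w]-\cR[u]&=\cT_uw-(\beta_u\cdot\nabla u)w-h\mathcal D_uw+O\big(Q+h^2|\nabla^3w|\big),\label{T2}
\end{align}
where
\[
Q=|w|\big(1+h|\nabla^2u|+h|\nabla u|^2+|w||\nabla u|\big)+\big(|w|+h|\nabla u|+h|\nabla w|\big)|\nabla w| .
\]
In \eqref{T2} we may also replace the two terms $h\mathcal D_uw$ and $h^2|\nabla^3w|$ by $O(h|\nabla^2w|)$. We call this the short form of \eqref{T2}.

\section{Outer and Shock-Profile Barriers}

In this section we construct an upper barrier ($\sigma=1$) and a lower barrier ($\sigma=-1$) for $\cR$ on $\{T\ge K\}$.

Here and below the parameters are chosen in this order: $K$ large, $\Lambda_0$ large, $\varepsilon_1$ small, $\Lambda$ large, $\eb$ small, $h$ small. The parameters $\Lambda_0$ and $\varepsilon_1$ first appear in Section~5. Unmarked constants depend on none of the parameters. A constant $C_K$ may depend on $K$, and $C_\sharp$ on $K,\Lambda_0,\varepsilon_1$. The symbol $o(1)$ denotes a quantity that this order of choices makes as small as we wish. Set
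\[
E=\Lambda e^{\Lambda(t-\tin)},\qquad M=Eh\big(\Lambda d_h^{-5/2}+d_h^{-9/2}\big),\qquad M'=M+h^{5/4}d_h^{-6}.
\]
By Young's inequality $M\ge\Lambda^{1/4}Ehd_h^{-4}$. Hence
\begin{equation}\label{absorb}
C_\sharp Eh\,d_h^{-4}=o(1)M .
\end{equation}

\subsection{The outer barrier}

Define
\[
u=\theta^0+h\theta_1+\sigma g,\qquad g=EhP^{5/4}+h^{5/4}P^2,
\]
and let $u^\pm$ be the two branches of $u$ on $\cZ$.

\begin{prop}\label{outer}
Let $T\ge K$. Outside the strip, $\sigma\cR[u]\ge cM'$. On $\cZ$,
\[
|\cR[u^\pm]|\lesssim1+M',\qquad\sigma\cR[u^\pm]\ge cM'-C\,1_{\{\pm\zeta\le1\}} .
\]
\end{prop}

\begin{proof}
Suppose first that, at the point considered, $Z$ is the branch of $Z^0$ belonging to our branch of $u$. Then \eqref{T1} gives $\cR[\theta^0]=-hD\,\pa P+O(hd^{-4})$. Also $\beta_u\cdot\nabla\theta^0=\gamma P+O(d^{-1})$.

Apply the short form of \eqref{T2} with $w=h\theta_1+\sigma g$. By \eqref{TP}, the contribution of $h\theta_1$ cancels $-hD\,\pa P$, and
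\begin{equation}\label{gain}
(\cT-\gamma P)g=\Lambda EhP^{5/4}+\tfrac14\gamma EhP^{9/4}+\gamma h^{5/4}P^3+O(Ehd^{-4}).
\end{equation}
With $\bar w=hd^{-3}+Ehd^{-5/2}$, the remaining errors are bounded by
\[
\bar w\,(d^{-1}+hd^{-6})+\bar w^2d^{-3}\lesssim Ehd^{-4}+o(1)M',
\]
because $hd^{-4}\le K^{-2}$ and $Ehd^{-7/2}\le Eh^{1/8}$. By \eqref{absorb}, $\sigma\cR[u]\asymp M'$.

The supposition holds outside the strip, and it holds for $u^\pm$ when $\pm\zeta\ge1$. At other points of $\cZ$, the line $Z$ differs from the relevant branch of $Z^0$ by $O(\lambda^2)$. Since $|\nabla u^\pm|\lesssim\lambda^{-2}$, this changes $\cR[u^\pm]$ by $O(1)$.
\end{proof}

\subsection{The shock-profile barrier}

We work on $\cZ\cap\{T\ge K\}$. There $h\lambda^{-4}=T^{-2}$ and $\kappa=\kappa_s$. For small $\eb$ we also have $u^\pm=\theta^\pm+O_*(h\lambda^{-3})$. We regard $m,\delta,\mu,k$ and $n=\nabla\rho$ as functions of $(\tau,x')$, by taking their values on $\Gamma$. Put
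\[
\hm=\tfrac12(u^++u^-),\qquad\hd=u^+-u^-,\qquad\epsilon=\lambda^{1/4}+T^{-1/4},\qquad S=\epsilon/\lambda .
\]
Since $\lambda(1+M')\lesssim E\Lambda\lambda^{1/2}+T^{-5/2}$, we have
\begin{equation}\label{small}
1+M'=o(1)S .
\end{equation}

Let $\Phi$ satisfy $\pa\Phi=\hd$ and $\Phi|_\Gamma=0$. With a large constant $A_0$, to be fixed independently of the parameters, define the phase
\[
\xi=\frac\Phi h+\sigma\Theta(\tau),\qquad\Theta=1+A_0\int_{K\sqrt h}^\tau\epsilon\,\frac{d\tau'}{\tau'} .
\]
The integral is at most $8\lambda^{1/4}+4K^{-1/4}$. So we may assume $1\le\Theta\le2$ and $A_0\epsilon\le1$. With $\ph=\ph(\xi;\mu)$, $\pi^\pm=\frac12\pm\ph$ and $\omega=\operatorname{sech}(b\xi)$, set
\begin{equation}\label{UII}
v=\pi^+u^++\pi^-u^-,\qquad U_\sigma^{\rm II}=u+\chi\Big(\frac\rho{c_1\lambda^3}\Big)\Big(v+\sigma\frac{hS}{\lambda^2}\omega-u\Big).
\end{equation}
Outside $\cZ$ we put $U^{\rm II}_\sigma=u$ and $\omega=0$.

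\begin{prop}\label{layer}
On $\{T\ge K\}$ we have $\sigma\cR[U_\sigma^{\rm II}]\ge c\,(M'+S\omega)$.
\end{prop}

The proof uses two lemmas. In both, powers of $\xi$ are harmless, since $\pi^+\pi^-$ and the derivatives of $\ph$ are $O(\omega^2)$.

\begin{lemma}\label{resid}
With $\mathsf B=\cT_{\hm}\xi-k\hd^2/h-D\,\pa\hd$, we have
\[
\cR[v]=\pi^+\cR[u^+]+\pi^-\cR[u^-]+\hd\,\ph'\,\mathsf B+O(\omega).
\]
\end{lemma}

\begin{proof}
The vector $\nabla\Phi-\hd n$ is $O_*(\lambda^2)$ and vanishes on $\Gamma$. Hence $\nabla\xi=\hd n/h+\mathsf t$ with $|\mathsf t|\lesssim\lambda^{-2}(1+|\xi|)$, and
\[
\Delta_e\xi=\hd n_e+h\,e\cdot\mathsf t+\tfrac12hn_e^2\,\pa\hd+O(h/\lambda).
\]
We have the exact identity $\Delta_ev=\sum_\pm\pi^\pm\Delta_eu^\pm+\hd(x+he)\,\Delta_e\ph$. Also $\Delta_e\mu=O(h/\lambda)$ and $\Delta_e\hd=hn_e\pa\hd+O(h/\lambda)$. Therefore $\Delta v=r^0+r^1+r^2$, where
\begin{align*}
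r_e^0&=\hd\,[\ph(\xi+\hd n_e)-\ph(\xi)]=O(\lambda^2\omega),\\
r_e^1&=\pi^+\Delta_eu^++\pi^-\Delta_eu^-=O(h\lambda^{-2}),\\
r_e^2&=h\hd\ph'\big(\tfrac32n_e^2\,\pa\hd+e\cdot\mathsf t\big)+O(h\omega)=O(h\lambda^{-1}\omega).
\end{align*}
Since $\cG(v,0)=0$, these sizes give
\[
\cG(v,\Delta v)=\cG(v,r^0)+\cG(v,r^1)+h\hd\ph'\big(3D\,\pa\hd+\beta(\hm)\cdot\mathsf t\big)+O(h\omega).
\]

For the first term, let $\hat\mu=(x,Z(\hm),\kappa,\hd,n)$. On $\Gamma$ we have $Z(m)=\bar y$. So $|\hat\mu-\mu|\lesssim|\rho|\lambda^{-2}+h\lambda^{-3}\lesssim h\lambda^{-3}(1+|\xi|)$. By \eqref{E} and \eqref{Elip},
\[
\cG(v,r^0)=\hd^2\ph'\big(n\cdot\beta(\hm)+\hd k\big)+O(h\omega).
\]

For the second term, $(v,r^1)$ is the affine combination of $(u^\pm,\Delta u^\pm)$ with weights $\pi^\pm$. The second derivative of $\cG$ along this line is $2h\hd\,\beta_u\cdot\nabla\hd+O(h)=2h\gamma\hd\,\pa\hd+O(h)$. The explicit profile at $\delta=0$ gives $\gamma\pi^+\pi^-=2D\ph'+O(\lambda\omega)$. The error formula for linear interpolation then yields
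\[
\cG(v,r^1)=\sum_\pm\pi^\pm\cG(u^\pm,\Delta u^\pm)-2hD\hd\ph'\,\pa\hd+O(h\omega).
\]

Finally, $\pa_tv=\sum_\pm\pi^\pm\pa_tu^\pm+\hd\ph'\pa_t\xi+O(\omega)$, because $\pa_t\mu=O(1/\lambda)$. The interpolation error in $f$ is $O(\omega)$. Adding the terms proves the lemma.
\end{proof}

\begin{lemma}\label{phase}
We have $\mathsf B=\big(\sigma\gamma A_0+o(1)(1+|\xi|)\big)\,\epsilon/\tau$.
\end{lemma}

\begin{proof}
On $\Gamma$ we have $\cT_{\hm}\Phi=\hd\,\cT_{\hm}\rho$, and $\cT_m\rho=\delta k$ by \eqref{jump}. Since $k=O(\lambda)$, it follows that
\[
|\mathsf B-\sigma\cT_{\hm}\Theta|\lesssim h^{-1}\lambda\big(|\hm-m|+\lambda|\hd-\delta|\big)+|\pa\hd|\qquad\text{on }\Gamma .
\]
The parity relations in \eqref{parity} give $|\hm-m|\lesssim h\lambda^{-2}+g$ and $|\pa\hd|\lesssim\lambda^{-1}+h\lambda^{-6}$ there. So the right-hand side is $O(\tau^{-1}(E\lambda^{1/2}+T^{-1/2}))=o(1)\epsilon/\tau$. As $\cT_{\hm}\Theta=(\gamma+o(1))A_0\epsilon/\tau$, the claim holds on $\Gamma$.

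Off $\Gamma$, we use $\pa[\beta(\hm)]=\beta_u\,\pa\hm+O(1/\lambda)$ and $\nabla\Phi=\hd n+O(\lambda^2)$ to compute
\[
h\,\pa\mathsf B=\cT_{\hm}\hd-\gamma\hd\,\pa\hm-hD\,\pa^2\hd+O(1)=\cR[u^+]-\cR[u^-]+O(1).
\]
The second equality is \eqref{T1} for $u^+$ minus \eqref{T1} for $u^-$. By Proposition~\ref{outer} and \eqref{small}, $h\,\pa\mathsf B=o(1)S$. Integrate from $\Gamma$ and use $|\rho|/h\lesssim(1+|\xi|)/\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{layer}]
We have $\ph'=\ph_*'+o(1)\omega^2$ and $\pi^\pm\ge-C\omega$. Also $|\pi^\pm|\lesssim\omega$ where $\pm\zeta\le1$. So the two lemmas, Proposition~\ref{outer} and \eqref{small} give
\begin{equation}\label{Rv}
\sigma\cR[v]\ge cM'+S\big(cA_0\ph_*'-o(1)\omega\big).
\end{equation}

Now apply \eqref{T2} at $v$, with $w=\sigma hS\lambda^{-2}\omega$. We have $|w|=o(1)\lambda$, $|\nabla^jw|\lesssim(\lambda/h)^j|w|$ and $|\nabla^jv|\lesssim\lambda(\lambda/h)^j$. So the error in \eqref{T2} is $o(1)|w|\lambda^2/h$. Lemma~\ref{phase} and $|\xi|\lesssim\lambda^4/h$ show that $\cT_{\hm}\xi=o(1)\lambda^2/h$. Thus
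\[
\cT_v\xi=(-\gamma\ph+o(1))\,\hd^2/h,\qquad\beta_u\cdot\nabla v=(\gamma\ph'+o(1))\,\hd^2/h .
\]
Derivatives of the amplitude $hS\lambda^{-2}$ cost only $\lambda^{-2}=o(1)\lambda^2/h$. Consequently
\[
\sigma\big(\cR[v+w]-\cR[v]\big)=S\,\frac{\hd^2}{\lambda^2}\Big(-D\omega''-\gamma\ph\omega'-\gamma\ph'\omega+o(1)\omega\Big).
\]
As $|\xi|\to\infty$, the first three terms in the bracket are asymptotic to $\gamma b(\frac12-\nu b)\omega$, and $\nu b$ is close to $\frac18$. Hence the bracket is at least $c\omega-C\ph_*'$. We fix $A_0$ so large that the negative term is absorbed by \eqref{Rv}. This proves the claim where the cutoff in \eqref{UII} equals $1$ at the point and its neighbors.

In the rest of $\cZ$ we have $\omega\lesssim e^{-cT^2}$. There $w=U_\sigma^{\rm II}-u$ satisfies $|\nabla^jw|\lesssim\lambda(\lambda/h)^je^{-cT^2}$ and $|\cT_uw|\lesssim h^{-1}\lambda^3e^{-cT^2}$. By \eqref{T2},
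\[
|\cR[U_\sigma^{\rm II}]-\cR[u]|+S\omega\lesssim\lambda^{-1}T^2e^{-cT^2}=o(1)\,h^{5/4}\lambda^{-6}.
\]
Proposition~\ref{outer} completes the proof.
\end{proof}

\section{Inner Barrier and Matching}

We now construct barriers on $\{T\le3K\}$ and join them to those of Section~4.

\subsection{The inner profile}

Let $X=h^{-3/4}\xb$, and define
\begin{equation}\label{pearcey}
\cU(T,X)=2\nu\,\pa_X\log\int_\R\exp\Big[\frac1{2\nu}\Big(Xr+\frac{Tr^2}2-\frac{\eta r^4}4\Big)\Big]dr .
\end{equation}
This is the profile of \cite{Il,CG}. It depends on $x'$ through $\nu$ and $\eta$. The integral solves the heat equation, so $\cU_T=\cU\cU_X+\nu\cU_{XX}$.

Let $\cU^\pm$ be given by the same formula, with the integral taken over $\pm r>0$. The two half-line integrals agree at $X=0$. Hence
\begin{equation}\label{split}
\cU=\sum_\pm\frac12\Big(1\pm\tanh\frac{\xi_0}{4\nu}\Big)\cU^\pm,\qquad\xi_0=\int_0^X(\cU^+-\cU^-)\,dX' .
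\end{equation}

\begin{lemma}\label{laplace}
Let $\mathfrak d=(T^6+X^4)^{1/12}\ge1$, and put $V=V(T,X)$, $V_1=\nu V_{XX}/V_X$. Outside $\{T>0,\ |X|<c_1T^{3/2}\}$ we have $\cU=V+V_1+O_*(\mathfrak d^{-7})$, where $V$ has the sign of $X$. Inside this set, $\cU^\pm=V^\pm+V_1^\pm+O_*(\mathfrak d^{-7})$.
\end{lemma}

\begin{proof}
The substitution $r\to\mathfrak dr$ gives a Laplace integral with large parameter $\mathfrak d^4$. The other parameters lie in a compact set. In each case the exponent has a unique, nondegenerate maximum, at the stated root. By Laplace's method, $2\nu$ times the logarithm of the integral equals
\[
XV+\tfrac12TV^2-\tfrac14\eta V^4+\nu\log V_X+\text{const}+O_*(\mathfrak d^{-4}).
\]
Differentiate in $X$.
\end{proof}

\subsection{The inner barrier}

With $\chi$ evaluated at $d/h^{2/9}$, set
\[
\theta^a=\chi\,(\theta_c+h^{1/4}\cU)+(1-\chi)(\theta^0+h\theta_1).
\]
Let $\chi_K=\chi(d/(Kh^{1/4}))$ and $P_h=\chi_Kh^{-1/2}+(1-\chi_K)P$. On $\{T\le3K\}$ the set $\cZ$ lies where $\chi_K=1$, so $\theta^a$ and $P_h$ are smooth there. We call $\{d\le3Kh^{1/4}\}$ \emph{the core}.

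Choose a smooth nondecreasing function $R(T)\ge1$, with $R'=\Lambda_0R$ on $|T|\le10K^2$ and $R'=0$ on $|T|\ge11K^2$. We require $\varepsilon_1\max R\le\frac12$. Define
\[
U_\sigma^{\rm I}=\theta^a+\sigma g^{\rm I},\qquad g^{\rm I}=EhP_h^{5/4}+\varepsilon_1R(T)h^{5/4}P_h^2 .
\]

\begin{prop}\label{inner}
On $\{T\le3K\}$ we have $\sigma\cR[U_\sigma^{\rm I}]\ge cM$.
\end{prop}

\begin{proof}
On $\{T\le3K\}$, the function $h^{1/4}\cU$ is $O_*(d_h)$ with constants $C_K$. By \eqref{T1}, \eqref{AB}, Lemma~\ref{Z} and the Burgers equation, $|\cR[\theta_c+h^{1/4}\cU]|\le C_K$. The proof of Proposition~\ref{outer}, with $g=0$, gives $|\cR[\theta^0+h\theta_1]|\lesssim hd^{-4}+h^2d^{-9}$.

By Lemmas~\ref{branch} and~\ref{laplace}, the two functions differ by $O_*(d^2+h^2d^{-7})$ for $d\ge Kh^{1/4}$. On $d\asymp h^{2/9}$ this is $O_*(d^2)$, so the cutoff contributes $O(1)$ to the residual. Hence
\begin{equation}\label{thetaa}
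|\cR[\theta^a]|\le C_K\big(hd_h^{-4}+h^{4/3}d_h^{-6}\big),\qquad\theta^a=\theta^0+h\theta_1+O_*(h^2d^{-7})\quad(d\ge Kh^{1/4}).
\end{equation}

Apply the short form of \eqref{T2} at $\theta^a$, with $w=\sigma g^{\rm I}$. In the core, \eqref{Ttau} gives
\[
\sigma\cR[U_\sigma^{\rm I}]\ge\varepsilon_1R\,h^{-1/4}\big(C_K^{-1}\Lambda_0-C_K\big)-C_\sharp Eh^{-1/8}.
\]
Take $\Lambda_0$ large. Since $M\lesssim E\Lambda h^{-1/8}$, the claim follows in the core for small $h$.

Outside the core we argue as for \eqref{gain}. The positive terms are at least $c(M+\varepsilon_1Rh^{5/4}d^{-6})$. The errors of relative size $hd^{-4}+g^{\rm I}/d=o(1)$ are absorbed by them. The term containing $\cT R$ is nonnegative, by \eqref{Ttau}. A spatial derivative of $R$ costs $C_\sharp h^{-1/2}$, so all other terms with derivatives of $R$ are at most $C_\sharp hd^{-4}$. These terms and the residual \eqref{thetaa} are absorbed, by \eqref{absorb} and because $\frac43>\frac54$.
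\end{proof}

\subsection{Matching}

Define the global barriers by
\[
U_\sigma=(1-\chi_0)U_\sigma^{\rm I}+\chi_0U_\sigma^{\rm II},\qquad\chi_0=\varkappa\big((T-2K)/\varepsilon_1\big).
\]

\begin{prop}\label{global}
We have $\sigma\cR[U_\sigma]\ge cM$ everywhere, and $\sigma\cR[U_\sigma]\ge c(M+S\omega)$ on $\{T\ge2K+1\}$.
\end{prop}

\begin{proof}
Only the slab $|T-2K|\le1$ remains. Let $w=U^{\rm II}_\sigma-U_\sigma^{\rm I}$. We first show that, on this slab,
\begin{equation}\label{order}
C_K^{-1}h^{5/4}d^{-4}\le\sigma w\le C_Kh^{5/4}d^{-4}.
\end{equation}
Outside the core, $\sigma w=(1-\varepsilon_1R)h^{5/4}P^2+O(h^2d^{-7})$ by \eqref{thetaa}. This gives \eqref{order}.

In the core, let $h\to0$ at fixed $(T,X,x')$. Then $h^{-1/4}(U_\sigma^{\rm II}-\theta_c)$ converges uniformly to a function $\cU_\sigma$ of the form \eqref{UII}. Its branches are $V^\pm+V_1^\pm+\sigma(V_X^\pm)^2$, and its profile is $\frac12\tanh(\xi/4\nu)$. For $|X|\ge c_1T^{3/2}$, Lemma~\ref{laplace} gives $\sigma(\cU_\sigma-\cU)\ge c\,\mathfrak d^{-4}$.

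For $|X|\le c_1T^{3/2}$ we compare with \eqref{split}. If $\sigma=1$, each branch of $\cU_\sigma$ exceeds $\cU^\pm$ by an amount $\asymp K^{-2}$. Therefore $\xi-\xi_0=\Theta+O(K^{-1/2})>0$. Since $\tanh$ is increasing, $\cU^+>\cU^-$ and $\omega>0$, we get $\cU_\sigma-\cU\ge cK^{-2}$. The case $\sigma=-1$ is symmetric. On the other hand, $|h^{-1/4}(U_\sigma^{\rm I}-\theta_c)-\cU|\le C_K\varepsilon_1\max R$ for small $h$. This proves \eqref{order} for small $\varepsilon_1$.

The same formulas give $|\nabla w|\le(C_Kd^{-3}+C_\sharp h^{-1/2})|w|\le C_Kh^{-1/2}$. Freeze $\chi_0$ at its value at the given point. The error formula for linear interpolation shows that $\cR$ of the combination differs from the combination of the residuals by at most $C_Kh^{-1/2}\chi_0(1-\chi_0)|w|$. Letting $\chi_0$ vary adds $w\,\cT_{U_\sigma}\chi_0$, and an error of size
\[
h|\nabla w||\nabla\chi_0|+h|w|\big(|\nabla^2\chi_0|+|\nabla U_\sigma||\nabla\chi_0|\big)\le C_\sharp hd^{-4}.
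\]
By \eqref{Ttau}, $\cT_{U_\sigma}\chi_0\ge c\,\varepsilon_1^{-1}h^{-1/2}\chi_0(1-\chi_0)$. Since $\sigma w>0$, this term absorbs the interpolation error for small $\varepsilon_1$. The last error is absorbed by \eqref{absorb}.
\end{proof}

We record the size of the barriers. Since $\hd\asymp\lambda$, there is $b_1>0$ with $\omega\lesssim e^{-b_1|\zeta|}$. Let $\mathfrak e=e^{-b_1|\zeta|}$ on $\{|\rho|\le c_1\lambda^3/2\}$, and $\mathfrak e=0$ elsewhere. Then
\begin{equation}\label{size}
|U_\sigma-\theta^0|+h|\nabla U_\sigma|\le\begin{cases}C\big(hd^{-3}+Ehd^{-5/2}+\lambda\mathfrak e\big),&d\ge2Kh^{1/4},\\ C_Kh^{1/4},&d\le4Kh^{1/4}.\end{cases}
\end{equation}
The phases for the two signs of $\sigma$ agree up to $o(1)|\xi|+O(1)$, and $|\ph\mp\frac12|\lesssim\omega^2$ for $\pm\xi>0$. So, reading $\omega$ as $0$ for $T<2K+1$,
\begin{equation}\label{size2}
|\nabla U_\sigma|\le C_\sharp d_h^{-2}+C\lambda^2\omega/h,\qquad|U_1-U_{-1}|\le C_\sharp Ehd_h^{-4}+C\lambda\omega .
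\end{equation}

\section{Approximation of $y^N$}

In this section we trap $y=y^N$ between the barriers and prove the main results.

Let $p_e^N=x_i\,\pa_{z_j}H_i(x^{(i)},z^i)$ for $e=e_{ij}$. Then $p_e^N=p_e(x,y,\Delta y)+O(h)$, and
\[
\cL=h^{-1}\sum_ep_e^N\Delta_e
\]
is the generator of the empirical distribution. Jumps that would leave $\Sigma$ have rate zero and are omitted. Where $x_i=0$, we define $y_i$ by $\pa_ty_i=\cL y_i+f_i(x,y)$ and $y_i(\tin)=y_i^{\rm in}$. These extra unknowns do not enter \eqref{nash}. As long as $y$ is bounded, at every lattice point
\begin{equation}\label{vec}
\pa_ty=\cL y+f(x,y)+O(h+|\Delta y|).
\end{equation}

Put $\theta=\ell y$ and $\Psi=y-Z(\theta)$. The barrier for $\Psi$ is $G=E\,R(T)\,W$, where
\[
W=\chi_Kh^{1/2}+(1-\chi_K)\,h\Big[\widetilde P+1_{\tau>0}\,\chi\Big(\frac\rho{c_1\lambda^3}\Big)\frac{\Omega(\zeta)}\tau\Big].
\]
The positive, exponentially decaying function $\Omega$ is chosen below, independently of the parameters. Thus
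\begin{equation}\label{G}
cEhd_h^{-2}\le G\le C_\sharp Ehd_h^{-2}.
\end{equation}

\begin{prop}\label{trap}
The solution exists on $[\tin,\eb]$. At all lattice points it satisfies
\begin{equation}\label{boot}
U_{-1}<\theta<U_1,\qquad|\Psi_i|<G\quad(1\le i\le q).
\end{equation}
\end{prop}

\begin{proof}
At $t=\tin$ we have $y-y^0=O(h)$, so \eqref{boot} holds for large $\Lambda$. Suppose that equality first occurs at $(t,x)$. Up to that time the arguments of the $H_i$ stay in the set where the $H_i$ are smooth. By Lemma~\ref{Z},
\begin{equation}\label{diff}
\Delta y=\kappa\,\Delta\theta+O(G),\qquad|\Delta\theta|\lesssim h|\nabla U_\sigma|+|U_1-U_{-1}| .
\end{equation}

\emph{1. Equality for $\theta$.} Suppose $\theta=U_1$ at $(t,x)$; the other case is symmetric. Then $\pa_tU_1\le\pa_t\theta$ and $\Delta_e\theta\le\Delta_eU_1$. By \eqref{diff}, $p_e^N$ is $p_e(x,Z(\theta),\kappa\Delta\theta)$ with the arguments of $H_i$ displaced by $O(G)$. Hold these displacements fixed, and regard $\sum_ep_e^N\Delta_e\theta$ as a function of $r=\Delta\theta$.

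Let $d\le d_0$, with $d_0$ a small constant. If the rate of $e=e_{ij}$ is positive, the derivative of this function in $r_e$ is $p_e^N+O(|r|)>0$. Otherwise, by (H4), $H_i$ is locally independent of $z_j$, and the function does not depend on $r_e$. So replacing $\Delta\theta$ by $\Delta U_1$ does not decrease it.

Let $d\ge d_0$. Here $|\nabla U_1|\lesssim1$. We first use $\cL\theta\le\cL U_1$, and then replace $\Delta\theta$ by $\Delta U_1$ in the rates. This costs $O(|U_1-U_{-1}|)$.

In both cases we finally remove the displacements. By \eqref{vec}, \eqref{size2} and \eqref{G},
\[
\cR[U_1]\lesssim(1+|\nabla U_1|)G+|U_1-U_{-1}|\le C_\sharp E\big(hd_h^{-4}+\omega\big).
\]
By \eqref{absorb} and $S\ge\lambda^{-3/4}$, the right-hand side is $o(1)(M+S\omega)$. This contradicts Proposition~\ref{global}.

\emph{2. The equation for $\Psi$.} Let $\mathsf Y=|y-y^0|+|\Delta y|+h$. By \eqref{size} and \eqref{diff}, $\mathsf Y\le C_Kh^{1/4}$ in the core. Outside it,
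\begin{equation}\label{Y}
\mathsf Y/d\le Chd^{-4}+C_\sharp Ehd^{-7/2}+C\mathfrak e\le o(1)+C\mathfrak e .
\end{equation}
Put $\cT^N=\pa_t-\sum_ep^N_e\,e\cdot\nabla$. Its drift differs from $\beta(x,y^0)$ by $O(\mathsf Y)$. Since $Z$ is affine in $\theta$, \eqref{vec} gives
\[
(\pa_t-\cL)\Psi=(I-\kappa\ell)f(x,y)-\big[(\pa_t-\cL)Z\big](\theta)+h^{-1}\sum_ep_e^N\Delta_e\kappa\,\Delta_e\theta+O(\mathsf Y),
\]
where the bracket is computed at fixed $\theta$. Where $Z=Z^0$, we have $[\cT_{y^0}Z](\theta^0)=(I-\kappa\ell)f(x,y^0)$. So Lemma~\ref{Z} bounds the right-hand side by $C(\mathsf Y/d+hd^{-4})$ there. In the strip outside the core it gives the bound $C$. Altogether,
\begin{equation}\label{source}
|(\pa_t-\cL)\Psi|\le\begin{cases}Chd^{-4}+C_\sharp Ehd^{-7/2}+C\mathfrak e&\text{outside the core},\\ C_K&\text{in the core}.\end{cases}
\end{equation}

\emph{3. The choice of $\Omega$.} In this step we work outside the core. By \eqref{TP} and \eqref{Y},
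\begin{equation}\label{LP}
(\pa_t-\cL)(h\widetilde P)\ge chd^{-4}-Chd^{-3}-C\mathfrak e .
\end{equation}
In the strip this holds because the left-hand side is $O(1)$, as in Lemma~\ref{Z}.

On $\cZ$ write $\cT^N\zeta=-\mathfrak b\,\tau/h$. By \eqref{AB},
\[
\mathfrak b=\frac{\gamma(\theta^0-\theta_c)}\lambda-\frac{\rho\,\cT^N\tau}{2\lambda^3}+O\Big(\lambda+\frac{\mathsf Y}\lambda\Big).
\]
The first term has the sign of $\zeta$ and is bounded away from zero. The second is $O(c_1)$, and we fix $c_1$ so that it is at most half the first. By \eqref{Y}, there are constants $b_2,b_3,L>0$ such that $|\mathfrak b|\le b_2$, and $\mathfrak b\operatorname{sgn}\zeta\ge b_3$ for $|\zeta|\ge L$.

Choose $\Omega_0$ smooth, even and vanishing at infinity, as follows. On $[0,L]$ let $-\Omega_0'=\sinh(b_4\zeta)$, with $b_4\min D\ge b_2+1$. On $[L,\infty)$ let $-\Omega_0'$ be positive, with logarithmic derivative at least $-b_5$ and eventually equal to $-b_5$. Here $b_5=\min\{b_1,b_3/(2\max D)\}$. Then
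\[
-D\Omega_0''-\mathfrak b\,\Omega_0'\ge c\,\Omega_0\gtrsim\mathfrak e,\qquad|\Omega_0^{(j)}|\lesssim\Omega_0 .
\]
Taylor's formula gives
\[
(\pa_t-\cL)\big(h\tau^{-1}\Omega_0(\zeta)\big)=-D\Omega_0''-\mathfrak b\,\Omega_0'+o(1)\Omega_0\ge c\,\Omega_0 .
\]
Let $\Omega$ be a large multiple of $\Omega_0$. The cutoff in $W$ produces an error $O(e^{-cT^2})=o(1)h\lambda^{-4}$. With \eqref{LP} we obtain
\begin{equation}\label{LW}
(\pa_t-\cL)W\ge chd^{-4}-Chd^{-3}+\mathfrak e .
\end{equation}

\emph{4. Equality for $\Psi$.} If $\pm\Psi_i=G$ at $(t,x)$, then $(\pa_t-\cL)G\le|(\pa_t-\cL)\Psi|$ there, because the rates are nonnegative. On the support of $R'$ we have $|\nabla W|\le C_KWd_h^{-3}$. So the product rule and \eqref{Ttau} give
\[
(\pa_t-\cL)G\ge ER\Big[(\Lambda-C_\sharp)W+(\pa_t-\cL)W+c\frac{R'}Rh^{-1/2}W-o(1)hd_h^{-4}\Big].
\]
In the core, $|(\pa_t-\cL)W|\le C_K$ and $h^{-1/2}W\ge C_K^{-1}$. For large $\Lambda_0$ this contradicts \eqref{source}. Outside the core, \eqref{LW} gives
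\[
(\pa_t-\cL)G\ge cEh(\Lambda d^{-2}+d^{-4})+E\mathfrak e .
\]
We have $E\ge\Lambda$ and $\Lambda d^{-2}+d^{-4}\ge\Lambda^{1/4}d^{-7/2}$. For large $\Lambda$ this again contradicts \eqref{source}.

So equality never occurs. In particular the solution stays bounded, and it exists up to $\eb$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}]
Part (i) was proved in Section~3.2. By Lemma~\ref{Z},
\[
y^N-y^0=\kappa^0(\theta-\theta^0)+\Psi+O(hd_h^{-2}).
\]
With the parameters now fixed, \eqref{boot}, \eqref{size} and \eqref{G} give \eqref{main}.

For (iii), take $K\ge L^2$. In the stated region $U_\sigma=U^{\rm I}_\sigma$ and $P_h=h^{-1/2}$. Hence
\[
|\theta-\theta_c-h^{1/4}\cU|\le\varepsilon_1h^{1/4}\max R+Eh^{3/8},\qquad y^N=y_c+\kappa_c\vt+O(C_\sharp Eh^{1/2}).
\]
Let $h\to0$ and then $\varepsilon_1\to0$. The dependence of $\eb$ on these parameters does not matter, since $|t|\le Lh^{1/2}$. Finally, $\cU(0,\cdot)$ is smooth, while $V(0,X)=(X/\eta)^{1/3}$ is not. So the two differ, and the error at $t=0$ is at least $cN^{-1/4}$ for large $N$.
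\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Follow the flow of $\cT_{y^0}$ from $(t_0,x_0)$, with $t$ decreasing. It stays in $\Sigma$. It cannot reach $\Gamma$, because $\pm\cT_{y^\pm}\rho<0$ there by \eqref{AB}. It cannot reach the edge either. Indeed, a solution of \eqref{char} through the edge continues into $\tau>0$ with $|\vt|\lesssim\tau$, whereas $|\theta^0-\theta_c|\gtrsim\sqrt\tau$. So this trajectory is $\mathsf x(t)$, and $y^0$ is smooth in a tube around it.

In the tube, \eqref{main} shows that the drift of $x^N$ is $\beta(x,y^0)+O(h)$. The martingale part of $x^N$ has expected quadratic variation $O(h)$. The inequalities of Doob and Gr\"onwall give the estimate up to the exit time from the tube. Markov's inequality then bounds the probability of exit by the same quantity.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{profile}}

We use a long-wave implicit function argument, in the manner of Friesecke and Pego \cite{FP}. For profiles of conservative semi-discrete schemes, see Benzoni-Gavage \cite{Be}. Let $H_b^j$ be the space of $u$ with $\cosh(2b\xi)u\in H^j(\R)$. For $j\ge2$ put $\mathsf X_j=\{u\in H_b^{j+2}:u(0)=0\}\times\R$.

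\emph{1. The linear part.} With $p_e^0=p_e(x,\bar y,0)$, write $\cE=\mathsf M\ph''+\mathsf Q$, where
\[
\mathsf Mu=\sum_ep_e^0n_e^2\int_0^1(1-r)\,u(\cdot+r\delta n_e)\,dr,\qquad\mathsf Q=\sum_e\frac{p_e-p_e^0}\delta\,\mathsf d_e\ph-k\ph' .
\]
At frequency $\varpi$, the operator $\mathsf M$ has symbol $\mathsf m(\delta\varpi)$, with
\[
z^2\mathsf m(z)=iz\,n\cdot\beta(x,\bar y)+\sum_ep_e^0(1-e^{izn_e}),\qquad\mathsf m(0)=D_\mu>0 .
\]
Let $z\ne0$ be real. If the real part of the right-hand side vanishes, then every term of the sum vanishes. The first term is nonzero by (H3). So $\mathsf m$ has no real zeros. For large $|\operatorname{Re}z|$ the first term dominates.

Hence $|1/\mathsf m(z)-1/D_\mu|\lesssim|z|$ on a strip around the real axis, uniformly for $\mu$ near $\mu_*$. For small $\delta$, the operator $\mathsf M^{-1}-D_\mu^{-1}$ therefore maps $H_b^{j+1}$ to $H_b^j$ with norm $O(\delta)$.

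\emph{2. Existence.} Put $\ph=\ph_*+u$ and $\mathcal F(u,k;\mu)=\ph''+\mathsf M^{-1}\mathsf Q$. The quotient $(p_e-p_e^0)/\delta$ is a smooth function of $(\mu,\ph,\mathsf d\ph)$, and $\mathsf d_e\ph=n_e\int_0^1\ph'(\cdot+r\delta n_e)\,dr$. So $\mathsf Q$ is a smooth map from a ball of $\mathsf X_j$ to $H_b^{j+1}$, with bounds uniform in $\mu$. As a $C^1$ map into $H_b^j$, it differs from $(\gamma\ph-k)\ph'$ by $O(|\mu-\mu_*|)$. Here $\gamma$ and $D$ are taken at $x'=0$. Thus $\mathcal F(\cdot;\mu)-\mathcal F(\cdot;\mu_*)=O(|\mu-\mu_*|)$ in $C^1$.

We have $\mathcal F(0,0;\mu_*)=0$. The derivative at this point is
\[
(u,k)\mapsto\big(u'+4b\tanh(2b\xi)\,u\big)'-k\ph_*'/D .
\]
It is an isomorphism from $\mathsf X_j$ to $H_b^j$. Indeed, given $F\in H^j_b$, integration forces $k=-D\int F$. The primitive $F_1$ of $F+k\ph_*'/D$ then lies in $H_b^{j+1}$. The unique solution is
\[
u(\xi)=\cosh^{-2}(2b\xi)\int_0^\xi\cosh^2(2b\xi')F_1(\xi')\,d\xi',
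\]
and it lies in $H_b^{j+2}$ because $4b>2b$. The contraction principle gives a unique small zero of $\mathcal F$, of size $O(|\mu-\mu_*|)$. By uniqueness, it is the explicit profile when $\delta=0$.

\emph{3. Dependence on $\mu$.} Fix a large $j_0$. On one neighborhood of $\mu_*$, Step~2 applies for all $j\le j_0$. It gives the same solution at each level, and $\pa_{(u,k)}\mathcal F$ is uniformly invertible at each level. Every $\mu$-derivative of the symbols of $\mathsf M^{-1}$ and $\mathsf d_e$ is bounded by a power of $1+|\varpi|$. So each $\mu$-derivative of $\mathcal F$ costs a bounded number of levels.

Subtracting the equations for two values of $\mu$ shows that $(u,k)$ is Lipschitz in $\mu$ at a lower level. Passing to the limit in the difference quotient, at a still lower level, gives
\[
\pa_\mu(u,k)=-(\pa_{(u,k)}\mathcal F)^{-1}\pa_\mu\mathcal F .
\]
Iterating this identity gives any prescribed number of derivatives, provided $j_0$ is large enough. The pointwise bounds follow from the Sobolev embedding. Finally, \eqref{Elip} follows by differentiating $\mathsf M\ph''+\mathsf Q$ in $\mu$ with $\ph$ and $k$ held fixed. \qed

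\begin{thebibliography}{99}\small
\bibitem{ACG} J. Anderson, S. Chaturvedi and C. Graham, Shock formation in 1D conservation laws II: Vanishing viscosity, arXiv:2506.17156.
\bibitem{BC} E. Bayraktar and A. Cohen, Analysis of a finite state many player game using its master equation, \emph{SIAM J. Control Optim.} 56 (2018).
\bibitem{BZ} E. Bayraktar and X. Zhang, On non-uniqueness in mean field games, \emph{Proc. Amer. Math. Soc.} 148 (2020).
\bibitem{Be} S. Benzoni-Gavage, Semi-discrete shock profiles for hyperbolic systems of conservation laws, \emph{Physica D} 115 (1998).
\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, \emph{The Master Equation and the Convergence Problem in Mean Field Games}, Princeton University Press, 2019.
\bibitem{CDFP} A. Cecchin, P. Dai Pra, M. Fischer and G. Pelino, On the convergence problem in mean field games: a two state model without uniqueness, \emph{SIAM J. Control Optim.} 57 (2019).
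\bibitem{CD} A. Cecchin and F. Delarue, Selection by vanishing common noise for potential finite state mean field games, \emph{Comm. Partial Differential Equations} 47 (2022).
\bibitem{CDi} A. Cecchin and J. Dianetti, Convergence for linear quadratic potential mean field games, arXiv:2602.14842.
\bibitem{CP} A. Cecchin and G. Pelino, Convergence, fluctuations and large deviations for finite state mean field games via the master equation, \emph{Stochastic Process. Appl.} 129 (2019).
\bibitem{CG} S. Chaturvedi and C. Graham, The inviscid limit of viscous Burgers at nondegenerate shock formation, \emph{Ann. PDE} 9 (2023).
\bibitem{DF} F. Delarue and R. Foguen Tchuendom, Selection of equilibria in a linear quadratic mean-field game, \emph{Stochastic Process. Appl.} 130 (2020).
\bibitem{FM} P. C. Fife and J. B. McLeod, The approach of solutions of nonlinear diffusion equations to travelling front solutions, \emph{Arch. Ration. Mech. Anal.} 65 (1977).
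\bibitem{FP} G. Friesecke and R. L. Pego, Solitary waves on FPU lattices I, \emph{Nonlinearity} 12 (1999).
\bibitem{GMS} D. A. Gomes, J. Mohr and R. R. Souza, Continuous time finite state mean field games, \emph{Appl. Math. Optim.} 68 (2013).
\bibitem{GVW} D. Gomes, R. M. Velho and M.-T. Wolfram, Socio-economic applications of finite state mean field games, \emph{Philos. Trans. Roy. Soc. A} 372 (2014); arXiv:1403.4217.
\bibitem{GX} J. Goodman and Z. Xin, Viscous limits for piecewise smooth solutions to systems of conservation laws, \emph{Arch. Ration. Mech. Anal.} 121 (1992).
\bibitem{HL} T. Y. Hou and P. G. LeFloch, Why nonconservative schemes converge to wrong solutions: error analysis, \emph{Math. Comp.} 62 (1994).
\bibitem{HMC} M. Huang, R. P. Malham\'e and P. E. Caines, Large population stochastic dynamic games, \emph{Commun. Inf. Syst.} 6 (2006).
\bibitem{Il} A. M. Il'in, \emph{Matching of Asymptotic Expansions of Solutions of Boundary Value Problems}, American Mathematical Society, 1992.
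\bibitem{La} D. Lacker, On the convergence of closed-loop Nash equilibria to the mean field game limit, \emph{Ann. Appl. Probab.} 30 (2020).
\bibitem{LL} J.-M. Lasry and P.-L. Lions, Mean field games, \emph{Jpn. J. Math.} 2 (2007).
\bibitem{WYZ} C. Wang, Y. Yang and Z. Zhang, The inviscid limit of viscous Burgers through shock formation and development, arXiv:2610.16420.
\bibitem{YZ} H. Yin and L. Zhu, Formation and construction of a multidimensional shock wave for the first order hyperbolic conservation law with smooth initial data, arXiv:2103.12230.
\end{thebibliography}

\end{document}
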